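# Undecidability of the conjugacy problem in abelian-by-polycyclic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely presented extension of an abelian group by a nilpotent group of class two which has undecidable conjugacy problem. This gives a negative solution to Remeslennikov's problem on conjugacy in finitely generated abelian-by-polycyclic groups. Our group is linear. We also prove that, for a virtually polycyclic group $P$, the conjugacy problem is decidable in all finitely generated extensions of abelian groups by $P\times P$ if and only if $P$ is virtually abelian.

## 1. Introduction

Let $F$ be a free group of finite rank and $N\unlhd F$. A quotient $F/K$ with $N'\le K\le N$ is an extension of an abelian group by $F/N$. When $F/N$ ranges over the polycyclic groups, these quotients are exactly the finitely generated *abelian-by-polycyclic* groups. We consider four problems for such a group $G$. Elements are given as words in a fixed finite generating set.

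**$\mathbf{WP}(G)$, word problem.** Is a given element trivial?

**$\mathbf{PP}(G)$, power problem.** Given $u$ and $v$, is $v\in\langle u\rangle$?

**$\mathbf{MP}(G)$, membership problem.** Given $u_1,\dots,u_n$ and $v$, is $v\in\langle u_1,\dots,u_n\rangle$?

**$\mathbf{CP}(G)$, conjugacy problem.** Are two given elements conjugate?

Finitely generated abelian-by-polycyclic groups have strong finiteness properties. P. Hall [12] proved that they satisfy the maximal condition on normal subgroups. Jategaonkar [13] and Roseblade [22] proved that they are residually finite. Their word problem is decidable (see [4]), and Romanovskii [21] solved the membership problem in the abelian-by-nilpotent case. In contrast, Kharlampovich [14] constructed a finitely presented solvable group of derived length $3$ with undecidable word problem.

For polycyclic $F/N$, the conjugacy problem is decidable at both ends of the interval $N'\le K\le N$. For $K=N$ this is due to Remeslennikov [19] and Formanek [10]. The case $K=N'$ is handled by the Magnus embedding. In fact, Gul, Sohrabi and Ushakov [11], extending work of Matthews, Remeslennikov–Sokolov and C. Gupta, proved that
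$$\mathbf{CP}(F/N')\text{ is decidable}\iff \mathbf{PP}(F/N)\text{ is decidable}\tag{1}$$
for every recursively enumerable $N$.

When $F/N$ is abelian, the whole interval is covered by Noskov's theorem [18]: finitely generated metabelian groups have decidable conjugacy problem. See [16] for recent work on its complexity. Undecidable examples are known among abelian-by-free groups [7], but they rely on nonabelian free subgroups. The remaining question is due to Remeslennikov and appears as Problem (S6) in [6]:

*Is the conjugacy problem decidable in every finitely generated abelian-by-polycyclic group?*

### 1.1. Our contribution

We show that the answer is negative, even for finitely presented linear groups.

**Theorem 6.2.** *There is a finitely presented group $G$ with undecidable conjugacy problem such that:*

- *(a) $G=A\rtimes Q$, where $A$ is torsion-free abelian and $Q$ is torsion-free nilpotent of class $2$ and Hirsch length $9$;*
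- *(b) $G'$ is nilpotent of class at most $2$;*
- *(c) $G$ is isomorphic to a group of triangular matrices over $\mathbb Q(x,y)$;*
- *(d) $\mathbf{WP}(G)$ is decidable in polynomial time, and $\mathbf{PP}(G)$ and $\mathbf{MP}(G)$ are decidable.*

By (a) and (b), Noskov's theorem fails if either of the two abelian layers is replaced with a nilpotent layer of class $2$. Our second theorem finds the exact boundary for classes of virtually polycyclic quotients closed under direct products.

**Theorem 7.4.** *Let $P$ be virtually polycyclic. The conjugacy problem is decidable in every finitely generated extension of an abelian group by $P\times P$ if and only if $P$ is virtually abelian.*

We also obtain finitely generated counterexamples whose abelian kernel has any prescribed prime exponent and whose quotient has Hirsch length $5$ (Corollary 7.2). The main construction has the following consequence for metabelian groups.

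**Corollary 6.3.** *There is a finitely presented metabelian group with an automorphism whose twisted conjugacy problem is undecidable.*

The proof starts from the fact that conjugacy to $u$ in $A\rtimes Q$ tests membership in $(u-1)A$. This subgroup need not be a submodule, so algorithms for Noetherian modules do not apply to it. We let $u-1$ act as a first-order differential operator. By the Leibniz rule, $u$ and the multiplications by units then generate a nilpotent group of class $2$.

Several ingredients are classical. Undecidability for differential equations goes back to Adler [2] and Denef–Lipshitz [9]; we prove the version we need directly. The arithmetic encoding of counter machines is that of Minsky [17] and Conway [8]. Such machines were used for solvable groups in [14]. Finite presentability comes from Baumslag's device [3] of inverting $1+x$.

## 2. Preliminaries: counter machines

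A *two-counter machine* has states $0,1,\dots,\ell$ and two counters holding nonnegative integers. State $0$ has no instruction. Every other state $i$ has exactly one instruction, which refers to one of the counters and has one of two forms:

- add $1$ to the counter and go to state $j$;
- if the counter is positive, subtract $1$ and go to state $j$; otherwise go to state $j'$.

Let $\mathcal H$ be the set of all $m\ge0$ such that the machine, started in state $1$ with counters $(m,0)$, reaches state $0$ with counters $(0,0)$. By Minsky's theorem [17, Chapter 14], there is a machine for which $\mathcal H$ is not recursive. Fix such a machine.

We encode the counters $(m_1,m_2)$ by the integer $2^{m_1}3^{m_2}$. The *configuration graph* $\Gamma$ has vertex set $\{0,\dots,\ell\}\times\mathbb Z$. Let $p\in\{2,3\}$ be the prime of the counter used in state $i$. An instruction of the first form contributes the edges
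$$(i,n)\to(j,pn)\qquad(n\in\mathbb Z).$$
An instruction of the second form contributes the edges
$$(i,pn)\to(j,n),\qquad (i,pn+b)\to(j',pn+b)\qquad(n\in\mathbb Z,\ 0<b<p).$$
Thus the edges fall into finitely many families, called *rules*. A rule $r$ has the form
$$(i_r,\,a_rn+b_r)\to(j_r,\,c_rn+d_r)\qquad(n\in\mathbb Z),$$
where
$$a_r,c_r\ge1\quad\text{and}\quad\max(a_r,c_r)\ge2.\tag{2}$$

**Lemma 2.1.** *The vertices $(1,2^m)$ and $(0,1)$ lie in the same component of the undirected graph underlying $\Gamma$ if and only if $m\in\mathcal H$.*

*Proof.* By construction, $m\in\mathcal H$ if and only if there is a directed path from $(1,2^m)$ to $(0,1)$. Every vertex has at most one outgoing edge, and $(0,1)$ has none. So the origin of an edge has a directed path to $(0,1)$ if and only if its terminus does. Hence the vertices having such a path form a component. ∎

## 3. Preliminaries: split extensions

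Modules are left modules, written additively. In $A\rtimes Q$ we have $qaq^{-1}=q\cdot a$. For group elements we put $u^q=q^{-1}uq$ and $[u,q]=u^{-1}u^q$. A *section* of a group is a quotient of a subgroup.

**Lemma 3.1.** *Let $a\in A$ and $u\in Q$. The elements $au$ and $u$ are conjugate in $A\rtimes Q$ if and only if $a\in(u-1)A$. In that case they are conjugate by an element of $A$.*

*Proof.* Let $b\in A$, $q\in Q$ and $u'=quq^{-1}$. Then
$$(bq)u(bq)^{-1}=\big((1-u')b\big)u'.$$
This equals $au$ exactly when $u'=u$ and $a=(1-u)b$. ∎

Let $k$ be $\mathbb Z$ or $\mathbb Z/p$ with $p$ prime. Call a finitely generated group $Q$ *$k$-hard* if there are a finitely generated $kQ$-module $A$, an element $u\in Q$, and a computable sequence $a_m\in A$ such that
$$a_m\in(u-1)A\iff m\in\mathcal H.$$
By Lemma 3.1, the finitely generated group $A\rtimes Q$ then has undecidable conjugacy problem.

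**Lemma 3.2.** *A finitely generated group with a $k$-hard section is $k$-hard.*

*Proof.* Let $Q_1\le Q$ have a $k$-hard quotient, with data $A,u,a_m$. Regard $A$ as a $kQ_1$-module and lift $u$ to $Q_1$. The finitely generated $kQ$-module $A^*=kQ\otimes_{kQ_1}A$ contains $A$ as a direct summand over $kQ_1$. Hence $A\cap(u-1)A^*=(u-1)A$. ∎

## 4. Flows on the configuration graph

### 4.1. Flows defined by polynomials

Let $k$ be a nonzero commutative ring, and let $\pi$ be a finitely supported $k$-valued function on the edges of $\Gamma$. The *net flow* of $\pi$ at a vertex is its sum over the outgoing edges minus its sum over the incoming edges.

Identify the finitely supported functions on vertices with the free $k[x^{\pm1}]$-module on $v_0,\dots,v_\ell$, so that the indicator of $(i,n)$ is $x^nv_i$. Describe $\pi$ by Laurent polynomials $f_r$, where the $n$th coefficient of $f_r$ is the value of $\pi$ on the $n$th edge of rule $r$. The net flow of $\pi$ is then the left-hand side of the equation
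$$\sum_r\Big(x^{b_r}f_r(x^{a_r})\,v_{i_r}-x^{d_r}f_r(x^{c_r})\,v_{j_r}\Big)=x^{2^m}v_1-x\,v_0.\tag{3}$$

**Lemma 4.1.** *Equation (3) has a solution in Laurent polynomials over $k$ if and only if $m\in\mathcal H$.*

*Proof.* If $m\in\mathcal H$, take the indicator function of the directed path from $(1,2^m)$ to $(0,1)$. Conversely, the net flow of a finitely supported function sums to zero over each component. If (3) holds, the component of $(1,2^m)$ must therefore contain $(0,1)$. Apply Lemma 2.1. ∎

### 4.2. Linear systems with separated variables

We use a second variable $y$ to express the substitutions in (3). Introduce unknowns $f_r,g_r,g'_r,h_r,h'_r$ for each rule $r$, and consider the equations
$$g_r-f_r-(y-x^{a_r})h_r=0,\qquad g'_r-f_r-(y-x^{c_r})h'_r=0,\tag{4}$$
$$\sum_r\big(x^{b_r}g_r\,v_{i_r}-x^{d_r}g'_r\,v_{j_r}\big)=x^{2^m}v_1-x\,v_0.\tag{5}$$
Collect the $f_r$ into a column $f$, the $g_r,g_r'$ into a column $g$, and the $h_r,h_r'$ into a column $h$. The system becomes
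$$M_1f+M_2g+M_3h=w_m.\tag{6}$$
The matrices $M_i$ have entries in $\mathbb Z[x,y]$ and do not depend on $m$. The column $w_m$ is computable from $m$.

Call a solution *separated* if $f$ does not depend on $x$ and $g$ does not depend on $y$. Put
$$R=\mathbb Z\big[x^{\pm1},\,y^{\pm1},\,(1+x)^{-1},\,(1+y)^{-1}\big].$$

**Proposition 4.2.** *For every nonzero commutative ring $k$, the following are equivalent:*

- *(a) $m\in\mathcal H$;*
- *(b) system (6) has a separated solution over $k[x^{\pm1},y^{\pm1}]$;*
- *(c) system (6) has a separated solution over $R$.*

*Proof.* Assume (a). Take a solution of (3), write each $f_r$ in the variable $y$, and put
$$g_r=f_r(x^{a_r}),\qquad g_r'=f_r(x^{c_r}).\tag{7}$$
Then (5) holds. Since $y-x^a$ divides $f_r(x^a)-f_r(y)$ in $k[x^{\pm1},y^{\pm1}]$, we can solve (4) for $h_r$ and $h'_r$. This proves (b), and the case $k=\mathbb Z$ proves (c).

Assume (b). Substituting $y=x^{a_r}$ and $y=x^{c_r}$ in the respective equations (4) gives (7). Then (5) becomes (3), and Lemma 4.1 gives (a).

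Assume (c). The same substitutions are ring homomorphisms $R\to\mathbb Q(x)$, so (7) holds again. Each of $f_r,g_r,g_r'$ is a rational function of one variable over $\mathbb Q$, with no complex poles outside $\{0,-1\}$.

Suppose that $f_r$ has a pole at $-1$, and let $a=\max(a_r,c_r)$. Then $f_r(x^a)$ has a pole at every root of $x^a=-1$. By (2), one of these roots lies outside $\{0,-1\}$, contradicting (7). Thus all $f_r$ are Laurent polynomials over $\mathbb Q$. They satisfy (3), so Lemma 4.1 with $k=\mathbb Q$ gives (a). ∎

## 5. A group of differential operators

The ring $R$ is closed under the derivations $\partial_x$ and $\partial_y$. Let $A_0$ be the free $R$-module of columns $\xi=(f,g,h)$, with blocks of the sizes occurring in (6). Define an additive map $L:A_0\to A_1$ by
$$L\xi=\big(M_1f+M_2g+M_3h,\ \partial_xf,\ \partial_yg\big),$$
where $A_1$ is the free $R$-module of columns of the appropriate size. A rational function over $\mathbb Q$ is independent of a variable exactly when the corresponding derivative vanishes. So Proposition 4.2 gives
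$$(w_m,0,0)\in L(A_0)\iff m\in\mathcal H.\tag{8}$$
Write $L=D_0+D_1\partial_x+D_2\partial_y$, where the maps
$$D_0\xi=(M_1f+M_2g+M_3h,0,0),\qquad D_1\xi=(0,f,0),\qquad D_2\xi=(0,0,g)$$
are $R$-linear.

Put $A=A_0\oplus A_1$. Every additive map $D:A_0\to A_1$ defines an automorphism $E(D)$ of the abelian group $A$:
$$E(D)(\xi,\eta)=(\xi,\ \eta+D\xi).$$
Note that $E(D)E(D')=E(D+D')$.

Let $T\le R^\times$ be generated by $x$, $y$, $1+x$ and $1+y$. By unique factorization, $T\cong\mathbb Z^4$. It acts faithfully on $A$ by multiplication. Define
$$u=E(L),\qquad Q=\langle T,u\rangle\le\operatorname{Aut}(A),\qquad G=A\rtimes Q.$$

### 5.1. Structure of the group

**Lemma 5.1.** *The group $Q$ has a central subgroup $Z\cong\mathbb Z^4$ such that $Q'=Z$ and $Q=(T\times Z)\rtimes\langle u\rangle$, with $u$ of infinite order. The group $G'$ is nilpotent of class at most $2$.*

*Proof.* For $t\in T$, the Leibniz rule gives
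$$t^{-1}Lt=L+\Delta_t,\qquad\text{where }\ \Delta_t=\frac{\partial_xt}{t}D_1+\frac{\partial_yt}{t}D_2.$$
Put $z_t=E(\Delta_t)$. Then
$$t^{-1}ut=uz_t.\tag{9}$$
The element $z_t$ commutes with $T$, because $\Delta_t$ is $R$-linear. It also commutes with $u=E(L)$. Hence it is central in $Q$.

We have $\Delta_{tt'}=\Delta_t+\Delta_{t'}$. If $\Delta_t=0$, then $t$ is constant, so $t=1$. Thus $t\mapsto z_t$ is an isomorphism from $T$ onto a central subgroup $Z$. By (9), $Q'=Z$.

Since $Z$ acts trivially on $A_1$, we have $T\cap Z=1$. The subgroup $T\times Z$ is abelian and normal. By (9), $u^n$ does not centralize $T$ for $n\ne0$, so $u^n\notin T\times Z$. This proves the first assertion.

Finally, $G'\le AZ$. The derived subgroup of $AZ$ lies in $A_1$, which is central in $AZ$. ∎

Put $G_0=A\rtimes(T\times Z)$. This group is metabelian, and $G=G_0\rtimes\langle u\rangle$.

### 5.2. Finite presentation

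The next lemma is essentially due to Baumslag [3]. We include the argument.

**Lemma 5.2.** *The group $R^n\rtimes T$ is finitely presented for every $n$.*

*Proof.* Denote the generators $1+x$ and $1+y$ of $T$ by $\tilde x$ and $\tilde y$. Take letters $e_1,\dots,e_n$ and write
$$e_i(\alpha,\beta)=x^\alpha y^\beta e_i\,y^{-\beta}x^{-\alpha}.$$
Let $\widehat G$ be generated by $T$ and the $e_i$, subject to the relations of $T$, the relations
$$\tilde xe_i\tilde x^{-1}=e_i(0,0)e_i(1,0),\qquad \tilde ye_i\tilde y^{-1}=e_i(0,0)e_i(0,1),$$
and the relations saying that all $e_i(\alpha,\beta)$ with $\alpha,\beta\in\{0,1\}$ commute. This is a finite presentation. Sending the $e_i$ to the standard basis defines an epimorphism $\widehat G\to R^n\rtimes T$.

Let $B_{p,q}\le\widehat G$ be generated by all $e_i(\alpha,\beta)$ with $0\le\alpha\le p$ and $0\le\beta\le q$. The group $B_{1,1}$ is abelian. Suppose that $B_{p,q}$ is abelian for some $p,q\ge1$.

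The group $B_{p+1,q}$ is generated by the abelian groups $B_{p,q}$ and $xB_{p,q}x^{-1}$. Its generators with $1\le\alpha\le p$ lie in both, so they are central. For $0\le\beta,\beta'\le q$, the abelian group $\tilde xB_{p,q}\tilde x^{-1}$ contains
$$e_i(0,\beta)\,e_i(1,\beta)\quad\text{and}\quad e_j(p,\beta')\,e_j(p+1,\beta').$$
Removing the central factors, we find that $e_i(0,\beta)$ commutes with $e_j(p+1,\beta')$. Hence $B_{p+1,q}$ is abelian. By symmetry, so is $B_{p,q+1}$.

It follows that the subgroup $B$ generated by all $e_i(\alpha,\beta)$ with $\alpha,\beta\in\mathbb Z$ is abelian. It is normalized by $x$ and $y$, and it contains $\tilde xB\tilde x^{-1}$ and $\tilde yB\tilde y^{-1}$. The normal closure $\widehat B$ of the $e_i$ is therefore the ascending union of the groups $(\tilde x\tilde y)^{-j}B(\tilde x\tilde y)^j$, so it is abelian.

As a $\mathbb ZT$-module, $\widehat B$ is generated by the $e_i$ and annihilated by $\tilde x-1-x$ and $\tilde y-1-y$. So it is an $R$-module generated by the $e_i$. These generators map to a basis of $R^n$, whence $\widehat B\to R^n$ is an isomorphism. Since $\widehat G/\widehat B=T$, the lemma follows. ∎

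**Corollary 5.3.** *The groups $G_0$ and $G$ are finitely presented.*

*Proof.* The series $A\rtimes T\unlhd G_0\unlhd G$ has factors $\mathbb Z^4$ and $\mathbb Z$. Its first term is finitely presented by Lemma 5.2, and finite presentability is preserved by extensions. ∎

### 5.3. Matrix representation

**Proposition 5.4.** *The group $G$ embeds in a group of invertible triangular matrices over $R$.*

*Proof.* Let $W=A_0\oplus A_0\oplus A_0\oplus A_1$. Define an injective additive map $J:A\to W$ by
$$J(\xi,\eta)=(\xi,\ \partial_x\xi,\ \partial_y\xi,\ \eta).$$
Its image spans $W$ over $R$. Indeed, $J(x\xi,0)-xJ(\xi,0)=(0,\xi,0,0)$, and similarly for $y$.

Define $R$-linear automorphisms $\hat t$ (for $t\in T$) and $\hat u$ of $W$ by
$$\hat t(\xi,\xi_1,\xi_2,\eta)=\big(t\xi,\ t\xi_1+(\partial_xt)\xi,\ t\xi_2+(\partial_yt)\xi,\ t\eta\big),$$
$$\hat u(\xi,\xi_1,\xi_2,\eta)=\big(\xi,\ \xi_1,\ \xi_2,\ \eta+D_0\xi+D_1\xi_1+D_2\xi_2\big).$$
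They are lower triangular, and they satisfy $\hat tJ=Jt$ and $\hat uJ=Ju$.

Since $J(A)$ spans $W$, an $R$-linear map $\hat q$ satisfying $\hat qJ=Jq$ is determined by $q$. So these formulas extend to a representation $q\mapsto\hat q$ of $Q$. It is faithful because $J$ is injective. The required embedding is
$$aq\ \longmapsto\ \begin{pmatrix}1&0\\ J(a)&\hat q\end{pmatrix}.\qquad\blacksquare$$

## 6. Algorithmic properties of the group $G$

### 6.1. Word, power and membership problems

**Proposition 6.1.** *$\mathbf{WP}(G)$ is decidable in polynomial time. The problems $\mathbf{MP}(G)$ and $\mathbf{PP}(G)$ are decidable.*

*Proof.* By Lipton and Zalcstein [15], the word problem of a finitely generated linear group over a field of characteristic zero is decidable in logarithmic space. This applies to $G$ by Proposition 5.4. By Romanovskii [21], finitely generated abelian-by-nilpotent groups have decidable membership problem. The power problem is a special case. ∎

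### 6.2. Conjugacy problem

**Theorem 6.2.** *The group $G$ is finitely presented, has properties (a)–(d) of Section 1.1, and has undecidable conjugacy problem. In fact, no algorithm decides whether a given element is conjugate to the fixed element $u$.*

*Proof.* Finite presentability is Corollary 5.3. Properties (a) and (b) follow from Lemma 5.1, property (c) from Proposition 5.4, and property (d) from Proposition 6.1.

Put $a_m=\big(0,(w_m,0,0)\big)\in A_0\oplus A_1$. The entries of $w_m$ are explicit polynomials in $x$, so a word representing $a_m$ can be computed from $m$. We have $(u-1)A=0\oplus L(A_0)$. By Lemma 3.1 and (8),
$$a_mu\text{ is conjugate to }u\iff (w_m,0,0)\in L(A_0)\iff m\in\mathcal H.$$
The set $\mathcal H$ is not recursive. ∎

### 6.3. Some related problems

The *twisted conjugacy problem* for an endomorphism $\varphi$ of a group asks, given $v$ and $w$, whether $w=gv\varphi(g)^{-1}$ for some $g$. Roman'kov and Ventura [20] solved it in finitely generated metabelian groups when $\varphi$ is the identity modulo an abelian normal subgroup containing the derived subgroup. Some restriction on $\varphi$ is necessary.

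**Corollary 6.3.** *The automorphism $\varphi(g)=ugu^{-1}$ of the finitely presented metabelian group $G_0$ has undecidable twisted conjugacy problem.*

*Proof.* The equation $a_m=g\varphi(g)^{-1}$ is equivalent to $a_mu=gug^{-1}$. By Lemma 3.1 and the proof of Theorem 6.2, it has a solution in $G_0$ if and only if $m\in\mathcal H$. ∎

Romanovskii's theorem does not extend to products of two subgroups.

**Corollary 6.4.** *There are finitely presented metabelian subgroups $H,H^*\le G$ such that membership in $H^*H$ is undecidable.*

*Proof.* Take $H=A_0\rtimes T$ and $H^*=uHu^{-1}$. Their images in $Q$ are $T$ and $\{tz_t\mid t\in T\}$, which intersect trivially. Hence
$$H^*H\cap A=u(A_0)+A_0=A_0\oplus L(A_0).$$
So $a_m\in H^*H$ if and only if $m\in\mathcal H$. ∎

Finally, write $G=F/K$. By (1) and Proposition 6.1, $\mathbf{CP}(F/K')$ is decidable, although $\mathbf{CP}(F/K)$ is not. In [11] this behavior was obtained from Miller's groups, which contain nonabelian free subgroups. It already occurs for solvable linear groups.

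## 7. Conjugacy problem over a prescribed quotient

In this section $Q$, $A$, $G$ and $u$ no longer denote the objects of Section 5. The ring $k$ is $\mathbb Z$ or $\mathbb Z/p$ with $p$ prime.

### 7.1. Undecidable cases

In Section 5, derivatives forced the unknowns to depend on one variable. Here the same is achieved by finiteness of support.

**Theorem 7.1.** *Let $Q$ be a finitely generated group with an element $u$ and an epimorphism $\chi=(\chi_1,\chi_2):Q\to\mathbb Z^2$. Suppose that for $i=1,2$ there are a subgroup $H_i\le\ker\chi$ and a homomorphism $\lambda_i:H_i\to\mathbb Z$ such that, for every $q\in Q$:*

- *(i) if $\chi_i(q)=0$, then $u^q\in H_i$ and $\lambda_i(u^q)=1$;*
- *(ii) if $\chi_i(q)\ne0$, then $\langle u^q\rangle\cap H_i=1$.*

*Then $Q$ is $k$-hard.*

*Proof.* By (i) with $q=1$, the element $u$ has infinite order and lies in $\ker\chi$.

Put $S=k[x^{\pm1},y^{\pm1}]$, $S_1=k[y^{\pm1}]$ and $S_2=k[x^{\pm1}]$. Let $B$ be the cokernel of the matrix $M_3$ over $S$, and let $a_m\in B$ be the image of $w_m$. Let $b_1,\dots,b_n\in B$ be the images of the columns of $M_1$ and $M_2$. Put $i(\nu)=1$ if $b_\nu$ comes from $M_1$, and $i(\nu)=2$ otherwise. By Proposition 4.2,
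$$a_m\in\sum_\nu S_{i(\nu)}b_\nu\iff m\in\mathcal H.\tag{10}$$

Let $q\in Q$ act on $B$ as multiplication by $x^{\chi_1(q)}y^{\chi_2(q)}$. Then $B$ is a finitely generated $kQ$-module, on which $u$, $H_1$ and $H_2$ act trivially. Let $A$ be the $kQ$-module obtained from $B$ by adjoining generators $e_1,\dots,e_n$ with relations
$$he_\nu=e_\nu+\lambda_{i(\nu)}(h)\,b_\nu\qquad(h\in H_{i(\nu)}).$$

As a $k$-module, $A$ is obtained from $B$ by adjoining the symbols $qe_\nu$ with relations
$$qhe_\nu=qe_\nu+\lambda_{i(\nu)}(h)\,qb_\nu\qquad(q\in Q,\ h\in H_{i(\nu)}).$$
Fix a set $\mathcal T_i$ of representatives of the cosets $qH_i$. Since $\lambda_i$ is a homomorphism and $H_i$ acts trivially on $B$, all these relations follow from those with $q\in\mathcal T_{i(\nu)}$ and $h\neq1$. The latter simply eliminate the symbols $qhe_\nu$. Therefore
$$A=B\oplus\bigoplus_\nu\ \bigoplus_{q\in\mathcal T_{i(\nu)}}k\,qe_\nu\tag{11}$$
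as a $k$-module. In particular, $B$ embeds in $A$, and $A/B$ is the permutation module $\bigoplus_\nu k[Q/H_{i(\nu)}]$.

We claim that
$$B\cap(u-1)A=\sum_\nu S_{i(\nu)}b_\nu.\tag{12}$$
If $\chi_{i(\nu)}(q)=0$, then (i) gives
$$(u-1)qe_\nu=q(u^q-1)e_\nu=qb_\nu.\tag{13}$$
Since $\chi$ is onto, these elements span the right-hand side of (12) over $k$. This proves one inclusion.

Conversely, suppose that $(u-1)a\in B$. The image of $a$ in $A/B$ is $u$-invariant and has finite support. So it is supported on finite $\langle u\rangle$-orbits. By (ii), the orbit of $qH_i$ is infinite whenever $\chi_i(q)\ne0$. Thus the expansion of $a$ in (11) involves only $B$ and elements $qe_\nu$ with $\chi_{i(\nu)}(q)=0$. Since $(u-1)B=0$, formula (13) gives the other inclusion.

The theorem follows from (10) and (12). ∎

Write $\gamma_jQ$ for the terms of the lower central series of $Q$.

**Corollary 7.2.** *A finitely generated group $Q$ is $k$-hard in each of the following cases:*

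- *(a) $\gamma_2Q/\gamma_3Q$ has torsion-free rank at least $2$;*
- *(b) $Q$ is free nilpotent of rank $2$ and class at least $3$;*
- *(c) $Q=P_1\times P_2$, where $P_1$ and $P_2$ are virtually polycyclic and not virtually abelian.*

*Proof.* By Lemma 3.2 we may pass to sections.

First suppose that $Q$ has an element $u$ for which $[u,Q]$ is central and free abelian of rank at least $2$. Factoring out a direct summand of $[u,Q]$, we may assume that it has a basis $z_1,z_2$. The formula
$$u^q=uz_1^{\chi_1(q)}z_2^{\chi_2(q)}$$
defines an epimorphism $\chi:Q\to\mathbb Z^2$. No power $u^n$ with $n\neq0$ is central, so $u,z_1,z_2$ freely generate a free abelian subgroup of $\ker\chi$. Theorem 7.1 applies with $H_1=\langle u,z_2\rangle$, $H_2=\langle u,z_1\rangle$, and $\lambda_i$ the exponent of $u$. For (a) and (b) it remains to find such an element.

(a) We may assume that $Q'$ is central and free abelian of rank at least $2$. Suppose that every $[u,Q]$ has rank at most $1$. Then each noncentral element determines a line in $Q'\otimes\mathbb Q$, and noncommuting elements determine the same line. For any two noncentral elements there is an element commuting with neither, since a group is not the union of two proper subgroups. So all the lines coincide and $Q'$ has rank $1$, a contradiction.

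(b) Pass to class $3$ and let $u$ be the commutator of the two generators. Then $[u,Q]=\gamma_3Q\cong\mathbb Z^2$.

(c) We first show that $P_i$ has a section $V_i\rtimes\langle\sigma_i\rangle$, where $V_i$ is free abelian of finite rank and $\sigma_i$ acts with infinite order.

If $P_i$ is virtually nilpotent, it has a nonabelian torsion-free nilpotent subgroup. Choose a noncentral element $v$ in the second center of that subgroup, and an element $\sigma_i$ of the subgroup not commuting with $v$. Take $V_i=\langle v,[v,\sigma_i]\rangle$.

Otherwise, take a normal series of $P_i$ with finite or free abelian factors. If $P_i$ acted on every factor through a finite group, it would be virtually nilpotent. So it has infinite image in $\mathrm{GL}(V_i)$ for some free abelian factor $V_i$. Torsion subgroups of $\mathrm{GL}_n(\mathbb Z)$ are finite, so some $\sigma_i\in P_i$ acts on $V_i$ with infinite order.

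We may now assume that $P_i=V_i\rtimes\langle\sigma_i\rangle$. Choose $v_i\in V_i$ with infinite $\sigma_i$-orbit. Rational eigenvalues of matrices in $\mathrm{GL}_n(\mathbb Z)$ equal $\pm1$, so $v_i$ is not an eigenvector of $\sigma_i^j$ for any $j\ne0$. Let $\chi_i$ be the exponent of $\sigma_i$, and put
$$u=(v_1,v_2),\qquad H_1=\langle v_1\rangle\times V_2,\qquad H_2=V_1\times\langle v_2\rangle.$$
With $\lambda_i$ the exponent of $v_i$, the hypotheses of Theorem 7.1 hold. ∎

The free nilpotent group of rank $2$ and class $3$ has Hirsch length $5$. Taking $k=\mathbb Z/p$ in (b) gives the examples of prime exponent mentioned in Section 1.1.

### 7.2. Decidable cases

We use Noskov's theorem in its uniform form [18, 5]: one algorithm decides conjugacy in every group given by a finite presentation in the variety of metabelian groups.

We also use elimination by Gröbner bases over $\mathbb Z$ (see [1, 4]). Given a homomorphism $\Lambda_1\to\Lambda_2$ of finitely presented commutative rings and finitely many elements of a finitely presented $\Lambda_2$-module, one can compute a presentation of the $\Lambda_1$-module they generate.

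Decidability of conjugacy does not pass to finite extensions in general. We therefore prove the next statement, which may be known to specialists.

**Proposition 7.3.** *Let $G$ be finitely generated, with an abelian normal subgroup $A$ such that $Q=G/A$ is virtually abelian. Then $\mathbf{CP}(G)$ is decidable.*

*Proof.* Fix a free abelian normal subgroup $Q_0\le Q$ of finite index $n$, and let $G_0$ be its preimage. Since $Q$ is finitely presented, $A$ is a finitely generated $\mathbb ZQ_0$-module. Fix a finite presentation of this module. As $\mathbf{WP}(G)$ is decidable, a word representing an element of $A$ can be rewritten in the module generators by enumeration.

By trying each coset of $G_0$, it suffices to decide, for given $u,v\in G$, whether $gug^{-1}=v$ for some $g\in G_0$. Modulo $A$ this reads
$$q\bar uq^{-1}\bar u^{-1}=\bar v\bar u^{-1},$$
which is a linear equation for $q\in Q_0$. If it has no solution, the answer is negative. Otherwise we conjugate $v$ and assume that $v=au$ with $a\in A$. A conjugator must now map into the centralizer $C$ of $\bar u$ in $Q_0$. We can compute a basis of $C$.

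For $g$ in the preimage of $C$, put $\delta(g)=gug^{-1}u^{-1}\in A$. Then
$$\delta(gh)=\delta(g)+g\cdot\delta(h),\qquad \delta(b)=(1-u)b\quad(b\in A).$$
So $\delta$ induces a derivation from $C$ to the $\mathbb ZC$-module $\bar A=A/(u-1)A$. A conjugator exists if and only if the image $\bar a$ of $a$ lies in $\delta(C)$.

Let $M\le\bar A$ be the $\mathbb ZC$-submodule generated by $\bar a$ and the values of $\delta$ on a basis of $C$. We show how to compute a presentation of $M$. Let $\Lambda\subseteq\mathbb ZQ_0$ be the subring generated by $C$ and the coefficients of the polynomials
$$\prod_{j=0}^{n-1}\big(X-\bar u^jq\bar u^{-j}\big),$$
where $q$ ranges over a basis of $Q_0$ and the inverses of its elements.

The ring $\Lambda$ is finitely generated, and $\bar u$ fixes it pointwise. The displayed monic polynomials give an explicit finite generating set of $\mathbb ZQ_0$, and hence of $A$, as a $\Lambda$-module. Elimination yields presentations of $\Lambda$ and of the $\Lambda$-module $A$. Since $u-1$ is $\Lambda$-linear, we obtain a presentation of $\bar A$ over $\Lambda$. A second elimination, for $\mathbb ZC\subseteq\Lambda$, gives a presentation of $M$.

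Let $C$ act on $M\oplus\mathbb Z$ by
$$c\cdot(b,j)=\big(c\cdot b+j\,\delta(c),\ j\big).$$
Then $\bar a\in\delta(C)$ if and only if $(0,1)$ and $(\bar a,1)$ are conjugate in $(M\oplus\mathbb Z)\rtimes C$. We have a finite metabelian presentation of this group, so Noskov's algorithm decides the question. ∎

**Theorem 7.4.** *Let $P$ be virtually polycyclic. The conjugacy problem is decidable in every finitely generated extension of an abelian group by $P\times P$ if and only if $P$ is virtually abelian.*

*Proof.* If $P$ is virtually abelian, apply Proposition 7.3. Otherwise apply Corollary 7.2(c) and Lemma 3.1. ∎

We do not know whether $P\times P$ can be replaced with $P$ in Theorem 7.4. Among free nilpotent quotients of finite rank, our results settle every case except the Heisenberg group.
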